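\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,geometry}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\newtheorem{example}[theorem]{\sc Example}

\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\e}{\varepsilon}
\newcommand{\m}{\setminus}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bP}{{\mathbb P}}
\renewcommand{\d}{{\mathrm{d}}}

\begin{document}

\title[Milnor fibrations characterise Thom regularity]{Milnor fibrations characterise Thom regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32S55, 32S60, 58K05, 14P15}
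\keywords{Milnor fibration, Thom regularity, control functions, relative conormal space}

\begin{abstract}
We prove that an analytic map germ is Thom regular if and only if it has a Milnor fibration for every subanalytic $C^1$ control function. For holomorphic germs, we also give a necessary and sufficient condition for a Milnor fibration in the balls of almost any Hermitian metric, and we find the exact dimensions in which singular germs with a Milnor tube exist.
\end{abstract}

\maketitle

\section{Introduction}

A holomorphic function germ fibres a thin tube inside any small ball \cite{Mi,Le}. A map germ $G$ with a target of higher dimension need not do so \cite{Sa}. The classical sufficient condition, due to Hamm and L\^e \cite{HL,Le}, is that the central fibre has a Thom $(a_G)$-regular stratification. It is not necessary: germs with a Milnor tube and no Thom stratification were found in \cite{ACT}, and Parameswaran and Tib\u ar \cite{PT} gave infinite families of them. Their paper ends by asking whether the shape of the neighbourhoods plays a role. Other shapes have since been considered in \cite{RSS}, and Fran\c ca, Ribeiro and de Melo \cite{FRM} have exhibited a real germ which fibres in suitable ellipsoids but not in round balls.

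We therefore include the neighbourhoods in the definition. A \emph{control function} is a subanalytic $C^1$ germ $\rho:(\bR^m,0)\to(\bR_{\ge0},0)$ which vanishes only at the origin. We put $B^\rho_\e:=\{\rho\le\e\}$.

\begin{definition}\label{d:fib}
Let $G:(\bR^m,0)\to(\bR^p,0)$, $m>p\ge1$, be an analytic germ of generic rank $p$, and let $V:=G^{-1}(0)$. We say that $G$ has a \emph{Milnor fibration for $\rho$} if there is a closed nowhere dense subanalytic set $\Delta\ni0$ in $\bR^p$ such that, for each small $\e>0$ and for some $\eta>0$,
\begin{equation}\label{eq:fib}
G:\ B^\rho_\e\cap G^{-1}(B^p_\eta\m\Delta)\longrightarrow B^p_\eta\m\Delta
\end{equation}
is a locally trivial topological fibration. If $\Sing G\subset V$ and $\Delta=\{0\}$, we speak of a \emph{Milnor tube fibration}.
\end{definition}

This notion is deliberately weak, since we shall draw conclusions from it. Conversely, the fibrations that we construct are independent of $\e$ and $\eta$, and they are tube fibrations whenever $\Sing G\subset V$. We address two problems:

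\smallskip
\noindent (i) determine what Thom regularity means in terms of Milnor fibrations;

\noindent (ii) (L\^e's problem, see \cite[\S1]{PT}) decide when a holomorphic map germ has a Milnor fibration in small balls.
\smallskip

Our main result, Theorem \ref{t:main}, solves (i): \emph{$G$ is Thom regular if and only if it has a Milnor fibration at the origin for every control function.} So every Milnor tube without Thom regularity, including those of \cite{ACT,PT}, is destroyed by some change of neighbourhoods. The same holds for stratified maps on singular spaces (Corollary \ref{c:strat}). The class $C^1$ cannot be replaced by $C^2$, as Example \ref{ex:c2} shows. That example also shows that the dimension criterion for Thom regularity of Henry, Merle and Sabbah \cite{HMS} fails over $\bR$.

For holomorphic germs, Theorem \ref{t:holthom} shows that \emph{it is enough to test the functions $\|\phi\|^2$, where $\phi$ is a finite holomorphic map.} It follows from Theorem \ref{t:le}, which solves (ii) for almost every metric: \emph{a Milnor fibration exists if and only if no limit tangent hyperplane is orthogonal to the corresponding limit secant. It exists for all Hermitian metrics if and only if each such hyperplane contains its secant.}

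Finally, Theorem \ref{t:dim} answers the holomorphic form of Milnor's question on the dimensions of non-trivial examples \cite[p.~100]{Mi}: \emph{for $p\ge2$, a singular flat germ $(\bC^n,0)\to(\bC^p,0)$ with a Milnor tube fibration exists if and only if $n\ge3p-1$}, and it is never Thom regular.

The closest earlier results concern transversality. For a fixed ball, smooth local triviality is equivalent to transversality of the nearby fibres to the sphere \cite{CMSS}; see also \cite{ART,JT} for this condition as a sufficient one. Trotman \cite{Tr} characterised Whitney's condition (a) by the stability of transversality, Trivedi and Trotman \cite{TT} did the same for $(a_G)$, and Kambouchner and Trotman \cite{KT} showed that $C^2$ transversals may miss (a)-faults. These works are the model for our use of $C^1$ test objects. Here, however, no stratification is given in advance, a single subanalytic function has to work at all small radii, and topological triviality itself has to fail.

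\section{Control functions and limits of conormals}

We fix representatives on a closed ball $\bar B$. \emph{Definable} means globally subanalytic. We use the standard properties of definable sets \cite{BM,Dr}, in particular the following.

\begin{enumerate}
\item[(F1)] A definable $C^1$ function on a definable manifold has finitely many critical values.
\item[(F2)] Let $Y\ne\emptyset$ be definable and let $u$ be a continuous definable function on the ambient space. For all but finitely many $t$, the set $Y\cap\{u=t\}$ has dimension $<\dim Y$, and its closure is $\overline Y\cap\{u=t\}$.
\item[(F3)] (Paw\l ucki \cite{Pw}) If $f$ is bounded and definable on $(0,1)^2$, then for some integer $q\ge1$ and some $u_0>0$ the function $f(u,\delta^q)$ extends analytically across $(0,u_0)\times\{0\}$.
\end{enumerate}

Let $A\subset B\m V$ be a definable analytic submanifold which $G$ maps submersively into a definable analytic submanifold $T\subset\bR^p$. The \emph{main case} is $A=B\m(V\cup\Sing G)$ and $T=\bR^p$. Put
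\[
C_A:=\{(x,\xi)\mid x\in A,\ \|\xi\|=1,\ \xi=0\text{ on }\ker\d_x(G_{|A})\},\qquad
\Lambda_A:=\overline{C_A}\cap\{x\in V\},
\]
where $\xi$ denotes a covector of $\bR^m$. We call $A$ \emph{Thom regular} if, near $0$, there is a definable stratification of $V$ such that $\xi$ vanishes on $T_xS$ whenever $(x,\xi)\in\Lambda_A$ and $x$ lies in the stratum $S$. In the main case we write $\Lambda$ and say that \emph{$G$ is Thom regular}. For $\Sing G\subset V$ this is the notion of \cite{PT}. In general it is the condition along $V$ for the regular fibres, as in the $\partial$-Thom regularity of \cite{ART}.

\begin{lemma}\label{l:arc}
If $A$ is not Thom regular, then there is an analytic arc $(x(s),\xi(s))$ in $\Lambda_A$ with $x(0)=0$ and $\langle\xi,\dot x\rangle\not\equiv0$.
\end{lemma}

\begin{proof}
By the uniformization theorem \cite[Theorem 0.1]{BM}, $\Lambda_A$ is the image of a compact analytic manifold under an analytic map. Let $\omega$ be the pull-back of the form $\langle\xi,\d x\rangle$.

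A non-zero analytic $1$-form germ is non-zero along some analytic arc through the base point. Indeed, suppose that its lowest order part at the point $a$ does not vanish on the vector $b$. Differentiating at $\lambda=0$ shows that, for large $N$, one of the arcs $sa+\lambda s^Nb$ will do.

Hence, if no arc as in the statement exists, $\omega$ vanishes on every component which meets $\{x=0\}$. Then, over a neighbourhood of $0$, the form $\langle\xi,\d x\rangle$ vanishes on every definable submanifold of $\Lambda_A$. Stratify the projection $\Lambda_A\to V$ so that strata submerse onto strata. If $(x,\xi)\in\Lambda_A$ and $x\in S$, every vector of $T_xS$ lifts to the stratum of $(x,\xi)$, and is therefore annihilated by $\xi$. So $A$ is Thom regular.
\end{proof}

The \emph{Milnor set} $M_\rho\subset A$ consists of the critical points of $\rho$ on the fibres of $G_{|A}$. The next lemma is classical, cf.\ \cite{Le,ACT,ART}.

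\begin{lemma}\label{l:suff}
If $A$ is Thom regular, then every control function satisfies
\begin{equation}\label{eq:tame}
\overline{M_\rho}\cap V\subset\{0\}\quad\text{near }0.
\end{equation}
In the main case, \eqref{eq:tame} implies that \eqref{eq:fib} is a fibration, independent of $\e$ and $\eta$, with $\Delta=\{0\}\cup G(\bar B\cap\Sing G)$.
\end{lemma}

\begin{proof}
Let $x\ne0$ be a point of $\overline{M_\rho}\cap V$ near $0$. By (F1) we have $\d_x\rho\ne0$, so $(x,\d_x\rho/\|\d_x\rho\|)\in\Lambda_A$. Thus $x$ is a critical point of $\rho$ on its stratum, which (F1) excludes for small $x$.

Now assume \eqref{eq:tame} and take small $\e'<\e$. For small $\eta$, the fibres over $B_\eta^p\m\Delta$ are regular, and $\rho$ has no critical point on them in the shell $\e'\le\rho\le\e$. Choose there a smooth vector field, tangent to the fibres, along which $\rho$ increases. Its flow identifies the tubes of radii $\e$ and $\e'$ with each other, and with a tube whose boundary is smooth and transversal to the fibres. Ehresmann's theorem applies to the latter.
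\end{proof}

\section{Thom regularity from Milnor fibrations}

\begin{theorem}\label{t:main}
Let $G:(\bR^m,0)\to(\bR^p,0)$, $m>p$, be an analytic germ of generic rank $p$. Then $G$ is Thom regular if and only if it has a Milnor fibration for every control function.
\end{theorem}

One direction is Lemma \ref{l:suff}. A locally trivial fibration is an open map, so the other direction is the main case of the following statement.

\begin{proposition}\label{p:bad}
Suppose that $A$ is not Thom regular. Then there is a control function $\rho$ with the following property. For every definable $\Delta\subset T$ with $\dim\Delta<\dim T$, every sufficiently small $\e>0$ and every $\eta>0$, the map $G:A\cap B^\rho_\e\to T$ fails to be open at some point lying over $B^p_\eta\m\Delta$.
\end{proposition}

\subsection{Proof of Proposition \ref{p:bad}}
We attach to the arc of Lemma \ref{l:arc} a surface in $A$, and we build $\rho$ so that it has a strict local minimum on the fibre through each point of this surface. The difficulty is that the surface may be asymptotically tangent to the fibres. Steps 2 and 3 deal with this.

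\medskip\noindent{\bf Step 1. The surface.}
After a linear change of coordinates, the half-branch $\{x(s)\mid s>0\}$ is the graph of an analytic map $\gamma$ over an interval $I=(0,u_0)$ of the first coordinate $u$. We shall shrink $u_0$ finitely many times without notice.

By (F2) and definable choice, there is a definable map $(u,\delta)\mapsto(x,\xi)\in C_A$ such that $x$ has first coordinate $u$, and $(x,\xi)$ tends to the point of the arc with parameter $u$ as $\delta\to0^+$. Call a definable function of $(u,\delta)$, $\delta\ge0$, \emph{regular} if it is analytic along $I\times\{0\}$. We only consider germs along this set. By (F3) we may assume that $x$ and $\xi$ are regular. After shrinking $I$, a non-zero regular function is a power of $\delta$ times a regular function without zeros.

Over $I$ we use the coordinates $(u,x')$, where $x':=(x_2,\dots,x_m)-\gamma(u)$, so that the half-branch is $\{x'=0\}$. The components of $x'(u,\delta)$ vanish for $\delta=0$. They do not all vanish identically, since $A\cap V=\emptyset$. Let $w$ be one of least order $e$ in $\delta$, and write $x'=(w,x'')$. After changing the sign of $w$ if necessary and reparametrising $\delta$, our map parametrises a surface
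\[
\Sigma:\qquad w=\delta^e>0,\qquad x''=\psi(u,w)=w\,\psi_0(u,\delta),\qquad\psi_0\text{ regular}.
\]
Write $\langle\xi,\d x\rangle=a\,\d u+b\,\d\delta$. The functions $a,b$ are regular, and $a(u,0)\ne0$ by the choice of the arc.

\medskip\noindent{\bf Step 2. $G$ has rank $2$ on $\Sigma$.}
Let $g:=G\circ x=\delta^kg_0$, with $k\ge1$ and $g_0$ regular without zeros. Then $\partial_ug=O(\delta^k)$, whereas $\partial_\delta g$ has exact order $k-1$. Suppose that $g$ has rank $\le1$ identically. Then $\partial_ug=\lambda\,\partial_\delta g$ with $\lambda=O(\delta)$. The vector $\partial_ux-\lambda\,\partial_\delta x$ is tangent to a fibre of $G_{|A}$, so $a=\lambda b=O(\delta)$. This is a contradiction.

Hence some minor $\partial_ug_i\,\partial_\delta g_j-\partial_ug_j\,\partial_\delta g_i$ equals $\delta^KJ$, with $J$ regular without zeros. The covector field
\[
\zeta:=J^{-1}(\partial_ug_i\,\d G_j-\partial_ug_j\,\d G_i)
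\]
along $\Sigma$ is regular, vanishes on the fibres, and satisfies $\langle\zeta,\d x\rangle=\delta^K\d\delta$.

\medskip\noindent{\bf Step 3. An exact conormal field.}
Since $a(u,0)\ne0$, we can solve the equation $\partial_\delta\sigma=(b/a)\,\partial_u\sigma$ modulo $\delta^K$, recursively, by a regular function
\[
\sigma=u+c_1(u)\delta+\dots+c_K(u)\delta^K .
\]
Then $\d\sigma=a^{-1}\partial_u\sigma\,\langle\xi,\d x\rangle+r\,\delta^K\d\delta$ with $r$ regular. So the field $\tilde\xi:=a^{-1}\partial_u\sigma\,\xi+r\zeta$ is regular, vanishes on the fibres of $G_{|A}$, and restricts to $\d\sigma$ on $\Sigma$.

\medskip\noindent{\bf Step 4. The control function.}
Consider $\psi$ and $\sigma$ as functions of $(u,w)$. The partial derivatives of $\psi$ are regular. So are those of $\sigma$, because $\d\sigma=\tilde\xi_{|\Sigma}$. We extend $\psi$ and $\sigma$ to $w<0$ as $C^1$ functions which are affine in $w$ there. Put $z:=x''-\psi(u,w)$. Along $\Sigma$ we have
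\[
\tilde\xi=\d\sigma+\langle\nu,\d z\rangle,
\]
where $\nu$ is the regular vector formed by the $x''$-components of $\tilde\xi$. Let $\nu_0(u):=\nu(u,0)$, and define near the half-branch
\[
\rho_1:=\sigma+\langle\nu_0,z\rangle+\theta+\|z\|^{3/2},\qquad
\theta:=\begin{cases}\dfrac{w^2}{w^2+\|z\|^2}\,\langle\nu-\nu_0,z\rangle&\text{if }w>0,\\[2mm]0&\text{if }w\le0.\end{cases}
\]
For $w>0$, the map $w^2z/(w^2+\|z\|^2)$ has bounded derivative and norm at most $w$. Locally uniformly in $u$, both $\nu-\nu_0$ and its $u$-derivative are $O(w^{1/e})$, and its $w$-derivative is $O(w^{1/e-1})$. Hence $\theta=O(w^{1+1/e})$ and $\d\theta=O(w^{1/e})$. So $\rho_1$ is definable and of class $C^1$. It equals $u$ on the half-branch and $\sigma$ on $\Sigma$, and $\d\rho_1=\tilde\xi$ along $\Sigma$.

Let $x_0\in\Sigma$. The function $\rho_1-\|z\|^{3/2}$ is analytic near $x_0$, and its restriction to the fibre of $G_{|A}$ is critical at $x_0$. By Step 2 the tangent spaces of this fibre and of $\Sigma$ meet only in $0$. So on the fibre $\|z\|$ is bounded below by a constant multiple of the distance to $x_0$. The term $\|z\|^{3/2}$ therefore dominates, and
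\begin{equation}\label{eq:min}
\text{$\rho_1$ has a strict local minimum at $x_0$ on the fibre through $x_0$.}
\end{equation}

For $L$ large, $\rho_1$ is defined on $\{0<u<u_0,\ \|x'\|<u^L\}$ and satisfies $u/2\le\rho_1\le2u$ there. Choose a semialgebraic $C^1$ function with values in $[0,1]$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Let $\chi$ be its composite with $\|x'\|^2/u^{2L}$, extended by $0$, and put
\[
\rho_2:=\chi\rho_1+(1-\chi)\|x\|.
\]
This function is definable, positive and $C^1$ on a punctured neighbourhood of $0$, and $\rho_2\le2\|x\|$. By \L ojasiewicz's inequality, $\|\d\rho_2\|$ is bounded by a negative power of $\|x\|$. Thus a high power $\rho$ of $\rho_2$ is a control function. As $\rho$ and $\rho_2$ have the same sublevel sets, we continue with $\rho_2$.

\medskip\noindent{\bf Step 5. Failure of openness.}
Let $N_\e$ be the set of $y\in T$ such that $\e$ is a critical value of $\rho_2$ on $A\cap G^{-1}(y)$. By (F1), each $y$ lies in finitely many $N_\e$. Hence $\{(y,\e)\mid y\in\Delta\cap N_\e\}$ has dimension $\le\dim T-1$, and (F2) gives
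\begin{equation}\label{eq:small}
\dim(\Delta\cap N_\e)\le\dim T-2\quad\text{for all small }\e.
\end{equation}

Fix such an $\e$. Since $\sigma(u,0)=u$, the curve $\{\sigma=\e\}\subset\Sigma$ tends to a point of the half-branch, which lies in $V$. Choose $x_0$ on this curve with $\|G(x_0)\|<\eta$ and with $\chi=1$ near $x_0$.

Identify a neighbourhood of $x_0$ in $A$ with $Q\times W$, where $Q$ is a closed ball, $W\subset T\cap B_\eta^p$ is a coordinate box, and $G$ is the projection to $W$. The differential of $\rho_2$ on $A$ at $x_0$ is non-zero and vanishes on the fibre. We may therefore assume that $\partial\rho_2/\partial y_1>0$ on $Q\times W$. By \eqref{eq:min} we may also assume that
\[
\mu(y):=\min_Q\rho_2(\cdot,y)
\]
is attained only in the interior of $Q$, and that $\mu(G(x_0))=\e$.

The function $\mu$ is continuous and strictly increasing in $y_1$. So $\{\mu=\e\}$ is a non-empty topological hypersurface, and it is contained in $N_\e$. By \eqref{eq:small} it contains a point $y\notin\Delta$. The set $(Q\times W)\cap\{\rho_2\le\e\}$ is a neighbourhood, in $A\cap\{\rho_2\le\e\}$, of a minimum point over $y$. Its image $\{\mu\le\e\}$ is not a neighbourhood of $y$. This proves the proposition, and Theorem \ref{t:main}. \qed

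\subsection{Singular spaces, and sharpness}
Let $X\subset\bar B$ be closed and definable. Take finite definable Whitney stratifications of $X\m V$ and of $\bR^p\m\{0\}$, with analytic strata, such that $G$ maps strata submersively to strata.

\begin{corollary}\label{c:strat}
All strata of $X\m V$ are Thom regular if and only if, for every control function $\rho$ and every small $\e$, there is $\eta>0$ such that $X\cap B^\rho_\e$ is a stratum-preserving locally trivial fibration over $T\cap B^p_\eta$, for each stratum $T$ of $\bR^p\m\{0\}$.
\end{corollary}

\begin{proof}
Such a fibration is open on each stratum, so Proposition \ref{p:bad} gives one implication. Conversely, by \eqref{eq:tame} the fibres of all strata are transversal to $\{\rho=\e\}$ near $V$. We conclude by Thom's first isotopy lemma, in its subanalytic $C^1$ version \cite[Theorem II.6.1]{Sh}.
\end{proof}

\begin{example}\label{ex:c2} \emph{$C^2$ control functions are not enough.}
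Define $G=(g,c):\bR^4\to\bR^2$, in coordinates $(s,a,b,c)$, by
\[
g:=a^3+ak^2+c^8(a+s)+c^7b^2,\qquad k:=b^2-c^3 .
\]
We have
\[
g_s=c^8,\qquad g_a=3a^2+k^2+c^8,\qquad g_b=4abk+2c^7b .
\]
Hence $\Sing G$ is the $s$-axis, which lies in $V$. At the points with $a=k=0$ and $c>0$, the covector $\d s+\d a+(2b/c)\,\d b$ is conormal to the fibre. It tends to $\d s+\d a$, and this happens at every point of the axis. So $G$ is not Thom regular.

Let $\rho$ be a control function of class $C^2$ outside $0$. We claim that \eqref{eq:tame} holds, so that $G$ has a Milnor tube fibration for $\rho$. At the regular points of $V$ this follows from (F1). On each half-axis near $0$ we have $\rho_s\ne0$, and $\rho_b$ vanishes either identically or nowhere. Suppose that a sequence in $M_\rho$ tends to a point of such a half-axis. Along it $(\rho_s,\rho_a,\rho_b)$ is a multiple of $(g_s,g_a,g_b)$, so $c\neq0$ and $g_a/g_s$ is bounded. Thus $a$ and $k$ are $O(c^4)$, whence $c>0$ and $|b|\sim c^{3/2}$. It follows that
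\[
|\rho_b/\rho_s|=|g_b/g_s|\sim2\sqrt c .
\]
So $\rho_b$ vanishes at the limit point, hence on the half-axis. As $\rho$ is $C^2$, we get $\rho_b=O(|a|+|b|+|c|)=O(c)$, a contradiction.

The same estimate shows that $\xi_s\xi_b=0$ on $\Lambda$ over the axis. Therefore $\dim\Lambda=3$, the dimension of the unit conormal bundle of a single fibre. Over $\bC$ the corresponding equality implies Thom regularity \cite{HMS}.
\end{example}

\section{Holomorphic maps and L\^e's problem}

Let $G:(\bC^n,0)\to(\bC^p,0)$, $n>p$, be holomorphic of generic rank $p$, and let $A$ be as in the main case. Let $\phi:(\bC^n,0)\to(\bC^N,0)$ be a finite holomorphic germ which is an immersion outside $0$. Each positive definite Hermitian form $h$ on $\bC^N$ gives a control function $\rho_h:=h(\phi,\phi)$. For $\phi=\mathrm{id}$ we get the balls of the metric $h$.

Write $\ell$ for lines and $H$ for hyperplanes through the origin of $\bC^N$, and put
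\[
C^\circ:=\{(x,\ell,H)\mid x\in A,\ \phi(x)\in\ell,\ \d_x\phi(\ker\d_xG)\subset H\}.
\]
This is a complex manifold of dimension $N+p-1$, and its closure $\tilde C$ in $B\times\bP^{N-1}\times\check\bP^{N-1}$ is analytic. We take limits twice, first towards $V\m\{0\}$ and then towards the origin:
\[
\Lambda^\circ:=\tilde C\cap\{x\in V\m\{0\}\},\qquad
D_\phi:=\overline{\Lambda^\circ}\cap\{x=0\}\subset\bP^{N-1}\times\check\bP^{N-1}.
\]
The projective variety $D_\phi$ does not depend on $h$. It is a relative version of the variety of limit secants and tangent hyperplanes of L\^e and Teissier \cite{LT}. Let $\Gamma_h$ be the compact manifold of pairs $(\ell,\ell^\perp)$, the orthogonal being taken for $h$.

\begin{theorem}\label{t:le}\
\begin{enumerate}
\item[(a)] If $D_\phi\cap\Gamma_h=\emptyset$, then $G$ has a Milnor fibration for $\rho_h$.
\item[(b)] For all $h$ outside a set of measure zero, the converse of {\rm(a)} holds.
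\item[(c)] $G$ has a Milnor fibration for all $\rho_h$ if and only if $\ell\subset H$ for every $(\ell,H)\in D_\phi$. Otherwise the fibration fails for a set of forms $h$ of positive measure.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{t:le}}
We also write $\Gamma_h$ for $B\times\Gamma_h$. The fibres of $G$ are complex, so the Milnor set $M$ of $\rho_h$ is identified with $C^\circ\cap\Gamma_h$.

\medskip\noindent{\bf (a)}
A point of $\overline M\cap V\m\{0\}$ lifts to $\Lambda^\circ\cap\Gamma_h$. If such points accumulate at $0$, then $D_\phi$ meets $\Gamma_h$. Otherwise Lemma \ref{l:suff} applies.

\medskip\noindent{\bf (b)}
Near $\{x=0\}$, take a finite Whitney stratification of $\tilde C$ in which $C^\circ$, $\Lambda^\circ$ and $D_\phi$ are unions of strata. The map $(\ell,h)\mapsto(\ell,\ell^\perp)$ is a submersion. So for almost every $h$ the manifold $\Gamma_h$ is transversal to all strata, and then $M$ is a manifold of real dimension $2p$.

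For almost every $h$, moreover, the degenerate critical points of $\rho_h$ on the fibres are nowhere dense in $M$. To see this, consider the manifold of all pairs $(x,h)$ with $x\in M_{\rho_h}$. Given such a pair, keep $h$ on the line $\bC\phi(x)$ and multiply it by $\lambda>0$ on the orthogonal hyperplane. The point $x$ remains critical. The Hessian on the fibre becomes $\lambda q_1+q_2$, with $q_1$ positive definite and $q_2$ independent of $\lambda$. It is degenerate for finitely many $\lambda$ only. So the degenerate pairs form a definable set of smaller dimension, and the assertion follows by counting dimensions.

Fix $h$ with both properties and assume that $D_\phi\cap\Gamma_h\ne\emptyset$. By transversality and the first isotopy lemma, a point of $\Gamma_h$ in the closure of a stratum $Z$ lies in the closure of $Z\cap\Gamma_h$. Applying this twice, we see that $\Lambda^\circ\cap\Gamma_h$ accumulates at $\{x=0\}$, and that it is contained in the closure of $C^\circ\cap\Gamma_h$. Thus $\overline M\cap V$ meets every small level of $\rho_h$.

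Let $\Delta$ be as in Definition \ref{d:fib}. At non-degenerate points $G_{|M}$ is a local diffeomorphism. Hence the set $M'$ of non-degenerate points outside $G^{-1}(\Delta)$ is dense in $M$. By (F2), for every small $\e$ and every $\eta$ there is $x\in M'$ with $\rho_h(x)=\e$ and $\|G(x)\|<\eta$.

By the Morse lemma, the fibre of \eqref{eq:fib} through $x$ is locally $\{q\le0\}$, for a non-degenerate quadratic form $q$ on $\bR^{2(n-p)}$. The index of $q$ is at most $n-p$, because $\rho_h$ is strictly plurisubharmonic near $x$. So this fibre has non-zero local homology at $x$ in a degree $\le n-p$. By Sard's theorem, almost all nearby fibres are manifolds with boundary of dimension $2(n-p)$, and they have no such local homology. Thus \eqref{eq:fib} is not locally trivial.

\medskip\noindent{\bf (c)}
If $\ell\subset H$ on $D_\phi$, then (a) applies to every $h$. Suppose that this is not so. By (b), it suffices to find a non-empty open set of forms $h$ with $D_\phi\cap\Gamma_h\ne\emptyset$.

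Let $Z$ be an irreducible component of $\overline{\Lambda^\circ}$ with $\dim Z\le N-1$. Write locally $H=\ker\beta$. We claim that the form $\langle\beta,\d\phi\rangle$ vanishes on $Z$. This is the specialisation principle of \cite{HMS,LT}, whose proof we recall. Let $L\subset\bC^p$ be a general line through $0$. Near a general point of $Z$, choose a component $Y$ of $\tilde C\cap G^{-1}(L)$. It has dimension $\ge N$, so $Y\cap\{G=0\}$ equals $Z$ there. It meets $C^\circ$, because $(\tilde C\m C^\circ)\cap G^{-1}(L\m\{0\})$ has dimension $\le N-1$. At a general point over $Z$, the normalisation of $Y$ is smooth and $G$ is a power of a local coordinate $t$. Our form vanishes on the hypersurfaces $t=\mathrm{const}\ne0$, hence also on $t=0$. This proves the claim.

Along an arc through $\{x=0\}$, the directions of $\phi$ and $\dot\phi$ have the same limit. The claim therefore gives $\ell\subset H$ on $Z\cap\{x=0\}$. So a point of $D_\phi$ with $\ell\not\subset H$ lies on a component of dimension $\ge N$. On $\tilde C$ the set $\{x=0\}$ is locally defined by a single component of $\phi$. Hence $D_\phi$ contains a complex submanifold $D_0$ of dimension $N-1$, passing through a point $(\ell,H)$ with $\ell\not\subset H$.

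Identify $\bC^N=\ell\oplus H$ with $\bC\oplus\bC^{N-1}$. Nearby lines and hyperplanes have coordinates $[1:a]$ and $[1:b]$. For $h=\operatorname{diag}(1,k)$, the manifold $\Gamma_h$ is $\{b=k\bar a\}$. Let $W$ be the tangent space of $D_0$, let $W_1:=\{a\mid(a,0)\in W\}$, and let $W_2$ be the projection of $W$ to the $b$-space. Then $\dim W_1+\dim W_2=N-1$. Positive Hermitian matrices are Zariski dense among complex matrices, so we can choose $k$ with $k\overline{W_1}\cap W_2=0$.

For small $\lambda>0$, the space $W$ meets $\{b=\lambda k\bar a\}$ only in $0$. Otherwise, letting $\lambda\to0$, we would find a unit vector $a\in W_1$ with $k\bar a\in W_2$. Hence $\Gamma_h$ meets $D_0$ transversally for $h=\operatorname{diag}(1,\lambda k)$, and the intersection persists for all nearby forms. \qed

\begin{example}
The regular fibres of $G=(xy,xz^2)$ are tangent to the field $(-2x,2y,z)$. So $D_{\mathrm{id}}$ consists of the pairs with $\ell=[0:y:z]$ and $H\ni(0,2y,z)$, together with the pairs with $\ell=[1:0:0]\subset H$. As $2|y|^2+|z|^2\ne0$, there is a Milnor fibration in the standard balls. By (c), there is none for a set of Hermitian metrics of positive measure.
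\end{example}

\subsection{Finite maps detect Thom irregularity}

\begin{theorem}\label{t:holthom}
A holomorphic germ $G$ as above is Thom regular if and only if it has a Milnor fibration for $\|\phi\|^2$, for every finite holomorphic germ $\phi$.
\end{theorem}

\begin{proof}
One direction is Lemma \ref{l:suff}. Assume that $G$ is not Thom regular. Identify real covectors with the real parts of complex ones. Then $\Lambda$ is the set of unit vectors of a complex analytic cone. Complexifying the arc of Lemma \ref{l:arc}, we get a holomorphic arc $(x(s),\xi(s))$ in this cone, with $x(0)=0$ and $\langle\xi,\dot x\rangle\not\equiv0$.

Say $x_1(s)\not\equiv0$, and let $f_1,\dots,f_r$ generate the ideal of the curve traced by $x(s)$. For small $s\neq0$ the $\d f_i$ span the conormal space of this curve. So along the arc
\[
\xi=a\,\d x_1+\sum b_i\,\d f_i,
\]
with meromorphic coefficients and $a\not\equiv0$. Choose $k$ so large that all $x_1^{k-1}b_i/a$ tend to $0$ with $s$. Choose $k'$ so large that all monomials of degree $k'$ are $o(x_1^k)$ along the arc. Put
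\[
\phi:=(x_1^k,\ f_1,\dots,f_r,\ \text{all monomials of degree }k'),\qquad
\beta:=\bigl(1,\ (kx_1^{k-1}b_i/a)_i,\ 0\bigr).
\]
The germ $\phi$ is finite, and it is an immersion outside $0$. The covector $\beta\circ\d\phi$ is a non-zero multiple of $\xi$, hence a limit of conormals to fibres. These conormals lift to covectors of $\bC^N$ which tend to $\beta$. So $(x(s),[\phi(x(s))],\ker\beta(s))\in\Lambda^\circ$ for $s\ne0$.

In the limit, $\ell$ is the first coordinate axis and $H$ is the complementary coordinate hyperplane. By Theorem \ref{t:le}(c), $G$ has no Milnor fibration for some $\rho_h$. Finally, $\rho_h=\|\phi'\|^2$, where $\phi'$ is $\phi$ followed by a linear automorphism.
\end{proof}

\section{Dimensions of holomorphic Milnor tubes}

In this section the balls are the standard ones.

\begin{theorem}\label{t:dim}
Let $n>p\ge2$ and $1\le c\le p$. A holomorphic germ $G:(\bC^n,0)\to(\bC^p,0)$ with $0\in\Sing G\subset V$, with $\operatorname{codim}V=c$, and with a Milnor tube fibration, exists if and only if
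\[
n\ge p+2c-1 .
\]
Such a germ is never Thom regular, and its Milnor fibre $F$ has Euler characteristic $0$. If $n=p+2c-1$, then $F$ has the rational homology of $S^{2c-1}$.
\end{theorem}

The flat case is $c=p$.

\begin{proof}
{\bf Step 1. The bound.}
Since $0\in\Sing G$, there is a linear form $v\ne0$ such that $f:=v\circ G$ has $\d_0f=0$. Let $Z$ be either $V$ or $\{f=0\}$, and let $T_\eta:=\bar B_\e\cap G^{-1}(B_\eta)$.

The inclusion $T_\eta\m Z\subset\bar B_\e\m Z$ is a homotopy equivalence. Indeed, the $T_\eta$ form a basis of neighbourhoods of $V\cap\bar B_\e$, and by the fibration the inclusions $T_{\eta'}\m Z\subset T_\eta\m Z$ are equivalences. The conic structure of $(\bar B_\e,Z,V)$ provides a second basis, consisting of star-shaped sets $U$, for which $U\m Z\subset\bar B_\e\m Z$ is an equivalence. Interleaving the two bases gives the assertion.

Take $Z=\{f=0\}$. Then $T_\eta\m Z$ is a bundle with fibre $F$ over the complement of a hyperplane in $B_\eta$. Its monodromy is trivial on homology, since $B_\eta\m\{0\}$ is simply connected. Passing to the infinite cyclic cover identifies $F$, up to homotopy and together with its monodromy, with the Milnor fibre of $f$. By A'Campo's theorem \cite{AC}, the monodromy of a holomorphic function germ with $\d_0f=0$ has Lefschetz number $0$. Hence $\chi(F)=0$.

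Take $Z=V$. By general position, $E:=T_\eta\m V$ is $(2c-2)$-connected. Consider the rational Wang sequence of $E$ over $S^{2p-1}$:
\[
H_{j+1}(E)\to H_{j-2p+2}(F)\to H_j(F)\to H_j(E)\to H_{j-2p+1}(F).
\]
If $c<p$, it shows at once that $\tilde H_j(F;\bQ)=0$ for $j\le2c-2$. If $c=p$, we need in addition that $G_*:H_{2p-1}(E)\to H_{2p-1}(S^{2p-1})$ is onto. This holds because $G$ is finite, hence of positive degree, on a general $p$-plane.

On the other hand, $F$ has no homology above degree $n-p$, by Morse theory for a strictly plurisubharmonic function. As $\chi(F)=0$, it follows that $n-p\ge2c-1$. In case of equality, the only non-zero reduced Betti number is $b_{2c-1}=1$.

\medskip\noindent{\bf Step 2. Examples.}
For $x\in\bC^c$ and $y\in\bC^{p+c-1}$, put
\[
G_i(x,y):=\sum_{j=1}^c x_j\,y_{i+j-1},\qquad i=1,\dots,p .
\]
For $x\ne0$ the linear map $y\mapsto G(x,y)$ is onto. So $0\in\Sing G\subset\{x=0\}\subset V$, and $\operatorname{codim}V=c$. Each conormal $\xi=v\circ\d G$ satisfies
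\[
\xi(x,0)=\xi(0,y)=v(G).
\]
In the limit at a point of $V$ these numbers vanish. For $x=0$ this follows from the first equality, and for $x\ne0$ from the boundedness of $v$. Hence limit hyperplanes contain the radial direction, and $\ell\subset H$ on $D_{\mathrm{id}}$. Theorem \ref{t:le}(a) and Lemma \ref{l:suff} give a Milnor tube fibration, in fact for every Hermitian metric. The argument is unchanged if we add unused variables, so all $n\ge p+2c-1$ occur.

\medskip\noindent{\bf Step 3. Thom irregularity.}
Suppose that a Thom stratification exists. After refining it, choose a stratum $S$ which is open in the smooth part of $\Sing G$. Let $P$ be a complex affine subspace complementary to $S$ at a point $x\in S$. At the regular points of $G$ near $x$, the conormal spaces to the fibres are uniformly close to the annihilator of $T_xS$. By continuity this includes the regular points on $V$. So $G_{|P}$ is a submersion on a punctured neighbourhood of $x$, and $x$ is a critical point of it. In particular $\dim P\ge p$. But the critical set of $G_{|P}$ is determinantal, so it has dimension at least $p-1>0$ at $x$. This is a contradiction.
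\end{proof}

\begin{remark}
Theorem \ref{t:le}(b) leaves undecided a null set of metrics. We also do not characterise the germs which have a Milnor fibration for at least one control function. In the real case, Example \ref{ex:c2} shows that having a fibration for all \emph{analytic} control functions is strictly weaker than Thom regularity. We do not know an intrinsic form of this weaker condition.
\end{remark}

\begin{thebibliography}{CMSS}

\bibitem[AC]{AC} N. A'Campo, \emph{Le nombre de Lefschetz d'une monodromie}, Indag. Math. 35 (1973).

\bibitem[ACT]{ACT} R. Ara\'ujo dos Santos, Y. Chen, M. Tib\u ar, \emph{Singular open book structures from real mappings}, Cent. Eur. J. Math. 11 (2013).

\bibitem[ART]{ART} R. Ara\'ujo dos Santos, M. Ribeiro, M. Tib\u ar, \emph{Fibrations of highly singular map germs}, arXiv:1711.07544.

\bibitem[BM]{BM} E. Bierstone, P. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES 67 (1988).

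\bibitem[CMSS]{CMSS} J.L. Cisneros-Molina, A. Menegon, J. Seade, J. Snoussi, \emph{Fibration theorems \`a la Milnor for differentiable maps with non-isolated singularities}, arXiv:2002.07120.

\bibitem[Dr]{Dr} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge Univ. Press, 1998.

\bibitem[FRM]{FRM} G. Fran\c ca, M. Ribeiro, M. de Melo, \emph{Milnor fibrations on $\rho$-tubes and $\rho$-spheres for real analytic map germs}, arXiv:2609.17374.

\bibitem[HL]{HL} H. Hamm, L\^e D.T., \emph{Un th\'eor\`eme de Zariski du type de Lefschetz}, Ann. Sci. \'Ec. Norm. Sup. 6 (1973).

\bibitem[HMS]{HMS} J.-P. Henry, M. Merle, C. Sabbah, \emph{Sur la condition de Thom stricte pour un morphisme analytique complexe}, Ann. Sci. \'Ec. Norm. Sup. 17 (1984).

\bibitem[JT]{JT} C. Joi\c ta, M. Tib\u ar, \emph{Images of analytic map germs, and singular fibrations}, arXiv:1904.07571.

\bibitem[KT]{KT} A. Kambouchner, D. Trotman, \emph{Whitney (a)-faults which are hard to detect}, Ann. Sci. \'Ec. Norm. Sup. 12 (1979).

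\bibitem[Le]{Le} L\^e D.T., \emph{Some remarks on relative monodromy}, in: Real and complex singularities (Oslo, 1976), 1977.

\bibitem[LT]{LT} L\^e D.T., B. Teissier, \emph{Limites d'espaces tangents en g\'eom\'etrie analytique}, Comment. Math. Helv. 63 (1988).

\bibitem[Mi]{Mi} J. Milnor, \emph{Singular points of complex hypersurfaces}, Ann. of Math. Studies 61, 1968.

\bibitem[PT]{PT} A.J. Parameswaran, M. Tib\u ar, \emph{Thom irregularity and Milnor tube fibrations}, arXiv:1606.09008.

\bibitem[Pw]{Pw} W. Paw\l ucki, \emph{Le th\'eor\`eme de Puiseux pour une application sous-analytique}, Bull. Polish Acad. Sci. Math. 32 (1984).

\bibitem[RSS]{RSS} M. Ribeiro, I. Santamaria, T. da Silva, \emph{Some remarks about $\rho$-regularity for real analytic maps}, arXiv:2308.13350.

\bibitem[Sa]{Sa} C. Sabbah, \emph{Morphismes analytiques stratifi\'es sans \'eclatement et cycles \'evanescents}, Ast\'erisque 101--102 (1983).

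\bibitem[Sh]{Sh} M. Shiota, \emph{Geometry of subanalytic and semialgebraic sets}, Birkh\"auser, 1997.

\bibitem[Tr]{Tr} D. Trotman, \emph{Stability of transversality to a stratification implies Whitney (a)-regularity}, Invent. Math. 50 (1979).

\bibitem[TT]{TT} S. Trivedi, D. Trotman, \emph{Detecting Thom faults in stratified mappings}, arXiv:1311.4061.

\end{thebibliography}

\end{document}
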